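# Energy-critical Schrödinger equation on non-compact symmetric spaces and in negative curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the defocusing energy-critical Schrödinger equation is globally well-posed and scatters, for arbitrary $H^1$ data, on every symmetric space of non-compact type of dimension $n\ge3$ and any rank. We also prove global well-posedness on every Cartan–Hadamard manifold of dimension $n\ge3$ with bounded geometry and pinched negative curvature, where we show that scattering can fail. Both results rest on an a priori estimate that transfers the Euclidean theorem to dispersive manifolds, without stability theory or induction on the energy.

## 1. Introduction

### 1.1. Background and motivation

Following Bourgain's work on radial data [Bou99], it was proved in [CKSTT08, RV07, Vis07] that, for $n\ge3$, every finite energy solution of

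$$
i\partial_tu+\Delta u=F(u),\qquad F(u)=|u|^{\frac4{n-2}}u,\qquad u(0)=u_0, \tag{1.1}
$$

on $\mathbb R^n$ is global and scatters. This paper studies the same question on a Riemannian manifold $M$, with $\Delta$ the Laplace–Beltrami operator. The difficulty is that the energy

$$
\mathcal E(u)=\int_M\Big(\tfrac12|\nabla u|^2+\tfrac{n-2}{2n}|u|^{\frac{2n}{n-2}}\Big)
$$

does not prevent concentration at arbitrarily small scales.

Ionescu, Pausader and Staffilani [IPS12] solved the problem on the hyperbolic space $\mathbb H^3$, using the Euclidean theorem as a black box, and suggested that their ingredients should extend to more general settings. Real hyperbolic spaces of higher dimension were treated recently by Zhang, Zheng and Zheng [ZZZ26], also by concentration-compactness and rigidity. In variable curvature, Jao [Jao19] handled small compactly supported perturbations of $\mathbb R^3$. See [IP12, Kwa24] for tori.

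On a general symmetric space of non-compact type, Anker, Meda, Pierfelice, Vallarino and Zhang [AMPVZ23] derived global dispersive and Strichartz estimates from pointwise kernel bounds and the Kunze–Stein phenomenon, extending [AP09, IS09]. For (1.1), they obtained global existence and scattering for *small* data. To our knowledge, the large data problem has remained open in higher rank, and even on complex hyperbolic spaces. We settle it here.

### 1.2. Statement of main results

We fix the exponents

$$
\alpha=\tfrac4{n-2},\qquad 2^*=\tfrac{2n}{n-2},\qquad 2_*=\tfrac{2n}{n+2},\qquad p_0=\tfrac{2(n+2)}{n-2},\qquad m=\tfrac{2(n+2)}n,
$$

and write $Z(I)=L^{p_0}(I\times M)$. We call (1.1) *globally well-posed* if the following hold:

- every $u_0\in H^1(M)$ gives a unique solution $u\in C(\mathbb R;H^1(M))$;
- its $L^2$ norm and energy are conserved;
- the map $u_0\mapsto u$ is continuous into $C(I;H^1(M))$ for every compact interval $I$.

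**Theorem 1.1.** *Let $\mathbb X$ be a symmetric space of non-compact type, of any rank and of dimension $n\ge3$. Then (1.1) is globally well-posed on $\mathbb X$, and*

$$
\|u\|_{Z(\mathbb R)}\le C(\|u_0\|_{H^1}).
$$

*Moreover, there exist $u_\pm\in H^1(\mathbb X)$ such that $\|u(t)-e^{it\Delta}u_\pm\|_{H^1}\to0$ as $t\to\pm\infty$.*

A complete manifold has *bounded geometry* if its injectivity radius is positive and its curvature tensor is bounded, together with each covariant derivative.

**Theorem 1.2.** *Let $M$ be a simply connected manifold of dimension $n\ge3$ with bounded geometry and sectional curvature at most $-\kappa^2<0$. Then (1.1) is globally well-posed on $M$, and for every bounded interval $I$,*

$$
\|u\|_{Z(I)}^{p_0}\le C(\|u_0\|_{H^1})\,(1+|I|). \tag{1.2}
$$

No symmetry, smallness or asymptotic structure of the metric is assumed. Theorem 1.2 follows from a linear estimate, Proposition 3.6, and the next criterion.

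**Theorem 1.3.** *Let $M$ be a manifold of dimension $n\ge3$ with bounded geometry, such that*

$$
\|e^{it\Delta}\|_{L^1\to L^\infty}\lesssim|t|^{-n/2}\qquad\forall\,0<|t|\le1. \tag{1.3}
$$

*Then (1.1) is globally well-posed on $M$, and (1.2) holds.*

**Remark 1.4.** The growth in (1.2) is optimal in the class of Theorem 1.2, and scattering fails in general there; see Proposition 3.9. We do not treat arbitrary Cartan–Hadamard manifolds, because our proof of (1.3) uses $\kappa>0$.

### 1.3. Strategy of proof

The usual approach [BG99, IPS12] decomposes the data into profiles, evolves each profile, and compares their sum with the true solution by a stability theorem. That last step is delicate in high dimension, where $F$ is not $C^2$ [TV05].

We work with the true solutions instead, on intervals where their $Z$ norm equals a fixed number $\Lambda$. Their blow-up limits solve the Euclidean equation. By dispersion, the incoming wave of each limit is also a limit of the *free* evolution of the initial data. Bessel's inequality then bounds all these limits at once, independently of $\Lambda$. A pointwise inequality shows that they account for the whole $Z$ norm, and this bounds $\Lambda$.

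Several ingredients have precedents. Kwak [Kwa24] proved global well-posedness on tori without stability theory. Discarding the distant past in Duhamel's formula is a device from [Bou99, Tao05], and the pointwise inequality is of Hedberg type [Hed72]. Our Morawetz inequality is that of [IS09], with the radial weight replaced by a Busemann function.

In variable negative curvature, lossless Strichartz estimates are known on non-trapping asymptotically hyperbolic manifolds [Che18], and on frequency-dependent time intervals under bounded geometry [HSTZ25]. We obtain (1.3) from a rearranged Hadamard parametrix. As in long-time WKB constructions [Ana08], the divergence of geodesics keeps the derivatives of the amplitudes under control.

### 1.4. Applications

The first application is asymptotic completeness, proved in Section 3.3.

**Corollary 1.5.** *In the setting of Theorem 1.1, the maps $u_0\mapsto u_\pm$ are bijections of $H^1(\mathbb X)$.*

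The estimate (1.3) passes to Riemannian products. It holds on symmetric spaces of non-compact type by [AMPVZ23, Theorem 1.1], and on the manifolds in (iii) below by [BGH10]. Together with Proposition 3.6 and Theorem 1.3, this gives the following.

**Corollary 1.6.** *In dimension $n\ge3$, equation (1.1) is globally well-posed on:*

*(i) the universal cover of any closed negatively curved manifold;*

*(ii) any finite product of such covers, Euclidean spaces and symmetric spaces of non-compact type;*

*(iii) any convex cocompact real hyperbolic manifold whose limit set has Hausdorff dimension less than $\frac{n-1}2$.*

## 2. Preliminaries

Throughout, $M$ has bounded geometry and $\langle f,h\rangle=\int f\bar h$. In normal coordinates on balls of a fixed small radius $\iota$, the metric, its inverse and all their derivatives are bounded uniformly in the center. The usual Sobolev embeddings hold, and

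$$
\|(1-\Delta)^{1/2}f\|_{L^p}\asymp\|f\|_{L^p}+\|\nabla f\|_{L^p}=\|f\|_{W^{1,p}}\qquad\forall\,1<p<\infty; \tag{2.1}
$$

see [Bak87] and [Tri92, Chapter 7].

Let $f_{x,\lambda}$ denote the mean of $f$ over the ball $B(x,\lambda)$. The local maximal operator $\mathcal Mf(x)=\sup_{\lambda\le\iota}|f|_{x,\lambda}$ is bounded on $L^p$ for $p>1$. Summing the $L^1$ Poincaré inequality over the balls $B(x,2^{-j}\lambda)$ gives, at every Lebesgue point of $f\in H^1$,

$$
|f(x)-f_{x,\lambda}|\lesssim\lambda\,\mathcal M|\nabla f|(x)\qquad\forall\,\lambda\le\iota. \tag{2.2}
$$

A pair $(p,q)$ is *admissible* if $2\le p\le\infty$ and $\frac2p+\frac nq=\frac n2$. For $T\in\{1,\infty\}$, we say that $M$ is *$T$-dispersive* if two conditions hold. First,

$$
\|e^{it\Delta}\|_{L^{2_*}\to L^{2^*}}\lesssim|t|^{-1}\qquad\forall\,0<|t|\le T. \tag{2.3}
$$

Second, for all admissible pairs, solutions of $i\partial_tu+\Delta u=G$ satisfy

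$$
\|u\|_{L^p(I;L^q)}\lesssim\|u(t_0)\|_{L^2}+\|G\|_{L^{\tilde p'}(I;L^{\tilde q'})}, \tag{2.4}
$$

uniformly over intervals $I\ni t_0$ of length at most $T$. By (2.1), both estimates also hold with $W^{1,q}$ in place of $L^q$.

If (1.3) holds, then $M$ is $1$-dispersive by interpolation and [KT98].

Let $\mathbb X=G/K$ be a symmetric space of non-compact type, with the metric given by the Killing form. By [AMPVZ23, Theorem 1.3], the norm in (2.3) is $O(|t|^{-1})$ for $|t|<1$ and $O(|t|^{-\nu/2})$ for $|t|\ge1$, where $\nu\ge3$ is the pseudo-dimension. By [AMPVZ23, Theorem 1.5], (2.4) holds on all intervals. Hence $\mathbb X$ is $\infty$-dispersive.

Set

$$
S(I)=L^\infty(I;H^1)\cap L^2(I;W^{1,2^*}),\qquad Y(I)=Z(I)\cap L^m(I;W^{1,m}),\qquad N(I)=L^{m'}(I;W^{1,m'}).
$$

The Sobolev and Hölder inequalities give $\|u\|_{Y}\lesssim\|u\|_{S}$ and

$$
\|F(u)\|_{N}\lesssim\|u\|_Z^\alpha\|u\|_{L^mW^{1,m}},\qquad\|F(u)\|_{L^2W^{1,2_*}}\lesssim\|u\|_S^{1+\alpha},\qquad\|F(u)\|_{L^2_{t,x}}=\|u\|_Z^{1+\alpha}. \tag{2.5}
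$$

The local theory follows the Euclidean pattern [CW90]. We recall the argument to show that it needs nothing beyond (2.1) and (2.4).

**Proposition 2.1.** *Let $M$ be $T$-dispersive and $u_0\in H^1$. Then (1.1) has a unique maximal solution in $C(I_{\max};H^1)$. It conserves the $L^2$ norm and the energy, and depends continuously on $u_0$ on compact subintervals. If $I\subset I_{\max}$ is compact, $|I|\le T$ and $t_0\in I$, then $u\in S(I)$ and*

$$
\|u\|_{S(I)}\le C(\|u\|_{Z(I)})\,\|u(t_0)\|_{H^1}. \tag{2.6}
$$

*The $Z$ norm is infinite near any finite endpoint of $I_{\max}$.*

*Proof.* Choose $I$ so that $\|e^{it\Delta}u_0\|_{Y(I)}\le\varepsilon$, with $\varepsilon$ small. By (2.4) and (2.5), the Duhamel map preserves the ball $\{\|u\|_{Y(I)}\le2\varepsilon\}$ and is a contraction for the $L^m_{t,x}$ distance, in which this ball is complete. The fixed point lies in $S(I)\cap C(I;H^1)$.

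If $u,v\in C(I;H^1)$ are two solutions, their ranges are compact in $L^{2^*}$. So $|u|^\alpha+|v|^\alpha$ is the sum of a bounded function and a function of arbitrarily small $L^\infty L^{n/2}$ norm. Uniqueness follows from (2.4), with $F(u)-F(v)$ placed in $L^1L^2+L^2L^{2_*}$.

Splitting $I$ into intervals of small $Z$ norm gives (2.6). If the $Z$ norm is finite near a finite endpoint, then $F(u)\in N$ there, so $u$ has an $H^1$ limit and extends.

If $u_k(0)\to u(0)$ in $H^1$, the contraction gives $u_k\to u$ in $L^m_{t,x}$. Moreover,

$$
\|F(u_k)-F(u)\|_N\lesssim\varepsilon^\alpha\|u_k-u\|_S+\|(F'(u_k)-F'(u))\nabla u\|_{L^{m'}_{t,x}}.
$$

The last term tends to $0$, because $|F'(u_k)-F'(u)|^{m'}$ is bounded in $L^{(n+4)/4}$ and tends to $0$ locally in measure, hence weakly. Thus $u_k\to u$ in $S(I)$, and this can be iterated.

Conservation of the $L^2$ norm follows by pairing the equation with $u$. For the energy, let $P=e^{\epsilon\Delta}$. Then

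$$
\tfrac{d}{dt}\mathcal E(Pu)=\operatorname{Re}\big\langle F(Pu)-PF(u),\,i\Delta Pu-iPF(u)\big\rangle.
$$

As $\epsilon\to0$, we have $Pu\to u$ in $Y(I)$, so the first factor tends to $0$ in $N(I)\cap L^2_{t,x}$. The time integral of the right side therefore tends to $0$. ∎

We use the Euclidean result in the following form.

**Theorem 2.2** ([CKSTT08] for $n=3$, [RV07] for $n=4$, [Vis07] for $n\ge5$). *If $U\in C(J;\dot H^1(\mathbb R^n))\cap L^{p_0}(J\times\mathbb R^n)$ solves (1.1) on an interval $J$ and $\|\nabla U(s)\|_{L^2}\le E$ on $J$, then $\|U\|_{L^{p_0}(J\times\mathbb R^n)}\le C(n,E)$.*

## 3. Proof of the main theorems

In the first two subsections, $M$ is $T$-dispersive and we prove the a priori estimate. We then turn to symmetric spaces and to negative curvature. Optimality is discussed last.

### 3.1. Limits along frames

A *frame* is a sequence $\mathbf p_k=(t_k,x_k,\lambda_k)\in\mathbb R\times M\times(0,\infty)$ with $\lambda_k\to0$, together with isometries $T_{x_k}M\simeq\mathbb R^n$. It defines the rescalings

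$$
\Gamma_kf(y)=\lambda_k^{\frac{n-2}2}f(\exp_{x_k}(\lambda_ky)),\qquad U_k(s)=\Gamma_k\,u_k(t_k+\lambda_k^2s),\qquad|y|<\iota/\lambda_k.
$$

The rescaled metrics $g_k$ converge to the Euclidean metric in $C^\infty_{\rm loc}$. With respect to $g_k$, the rescaling preserves the equation and the norms $\|\nabla u\|_{L^2_x}$, $\|u\|_{L^{2^*}_x}$, $\|u\|_{L^{p_0}_{t,x}}$ and $\|\nabla u\|_{L^m_{t,x}}$.

Put

$$
D(\mathbf p,\mathbf p')=\Big|\log\frac\lambda{\lambda'}\Big|+\frac{|t-t'|}{\lambda^2}+\frac{d(x,x')}\lambda .
$$

Two frames are *orthogonal* if $D(\mathbf p_k,\mathbf p_k')\to\infty$. This relation is symmetric.

**Lemma 3.1.** *Let $u_k\in C(\mathbb R;H^1)$ satisfy $\|u_k(t)\|_{H^1}\le E$ and*

$$
i\partial_tu_k+\Delta u_k=\mathbf 1_{I_k}(t)F(u_k), \tag{3.1}
$$

*where the $I_k$ are intervals, possibly empty. Given a frame, there is a subsequence along which the indicators of $J_k=\lambda_k^{-2}(I_k-t_k)$ converge a.e. to the indicator of an interval $J$, and $U_k\to U$ in $C_{\rm loc}(\mathbb R;L^2_{\rm loc}(\mathbb R^n))$. For all $s$, we have $U(s)\in\dot H^1$, $\|\nabla U(s)\|_{L^2}\le E$ and*

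$$
U(s)=e^{is\Delta}U(0)-i\int_0^se^{i(s-s')\Delta}\mathbf 1_J(s')F(U(s'))\,ds'. \tag{3.2}
$$

*In particular, limits of free solutions are free solutions.*

*Proof.* On each ball, $U_k$ is bounded in $L^\infty H^1$ and $\partial_sU_k$ is bounded in $L^\infty H^{-1}$. The Rellich and Arzelà–Ascoli theorems give the convergent subsequence. Lower semicontinuity bounds $\nabla U(s)$ in $L^2$ and $U(s)$ in $L^{2^*}$. Since $1+\alpha<2^*$, we have $F(U_k)\to F(U)$ in $L^1_{\rm loc}$, so the equation passes to the limit. Testing it against free Schwartz solutions gives (3.2). ∎

For the rest of this subsection, we assume in addition that

$$
I_k=[0,T_k],\qquad T_k\le T,\qquad\sup_k\|u_k\|_{S(I_k)}<\infty. \tag{3.3}
$$

We consider only frames with $t_k\in I_k$ for which the limits in Lemma 3.1 exist. The next lemma identifies the incoming wave of $U$.

**Lemma 3.2.** *The limit $U_-=\lim_{s\to-\infty}e^{-is\Delta}U(s)$ exists in $\dot H^1$, and*

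$$
\|U\|_{L^{p_0}(J\times\mathbb R^n)}+\|\nabla U(0)\|_{L^2}\le A\,\|\nabla U_-\|_{L^2}, \tag{3.4}
$$

*where $A$ depends only on $n$ and $E$. Furthermore,*

$$
\Gamma_k\,e^{it_k\Delta}u_k(0)\longrightarrow U_-\qquad\text{in }L^2_{\rm loc}(\mathbb R^n). \tag{3.5}
$$

*Proof.* By (3.3) and lower semicontinuity, $U\in L^{p_0}(J\times\mathbb R^n)$ and $\nabla U\in L^m(J\times\mathbb R^n)$. Hence $\nabla F(U)\in L^{m'}(J\times\mathbb R^n)$. The Euclidean Strichartz inequality and (3.2) show that $U\in C(\mathbb R;\dot H^1)$ and that $U_-$ exists.

By Theorem 2.2, we can split $\mathbb R$ into $C(n,E)$ intervals on which $\mathbf 1_JU$ has small $L^{p_0}$ norm. On each of them, the Strichartz norms of $\nabla U$ are at most a dimensional constant times $\|\nabla U\|_{L^2}$ at the left endpoint. For the first interval, that value is $\|\nabla U_-\|_{L^2}$. Iteration and the Sobolev inequality give (3.4).

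To prove (3.5), put $v_k(t)=e^{it\Delta}u_k(0)$. By Lemma 3.1, the sequence $\Gamma_kv_k(t_k)$ is precompact in $L^2_{\rm loc}$. Let $V\in\dot H^1$ be its limit along some subsequence. Fix $L>0$, and let $w_k$ be the free solution equal to $u_k$ at time $t_k-\lambda_k^2L$. Lemma 3.1, applied to $w_k$, gives

$$
\Gamma_kw_k(t_k)\to e^{iL\Delta}U(-L).
$$

On the other hand,

$$
w_k(t_k)-v_k(t_k)=-i\int_{-\infty}^{t_k-\lambda_k^2L}e^{i(t_k-t)\Delta}\mathbf 1_{I_k}(t)F(u_k(t))\,dt .
$$

By (2.3), the Cauchy–Schwarz inequality, (2.5) and (3.3),

$$
\|\nabla(w_k-v_k)(t_k)\|_{L^{2^*}}\lesssim(\lambda_k^2L)^{-1/2}\,\|F(u_k)\|_{L^2(I_k;W^{1,2_*})}\lesssim\lambda_k^{-1}L^{-1/2}.
$$

The map $\Gamma_k$ multiplies the $L^{2^*}$ norm of a gradient by $\lambda_k$. In the limit, we get

$$
\|\nabla(e^{iL\Delta}U(-L)-V)\|_{L^{2^*}}\lesssim L^{-1/2}.
$$

Letting $L\to\infty$ gives $\nabla V=\nabla U_-$. Both functions lie in $L^{2^*}$, so $V=U_-$. ∎

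**Lemma 3.3.** *For finitely many pairwise orthogonal frames $\mathbf p_k^j$, the corresponding incoming waves satisfy*

$$
\sum_j\|\nabla U^j_-\|_{L^2}^2\le E^2 .
$$

*Proof.* Take $\phi^j\in C_c^\infty(\mathbb R^n)$. For large $k$, let $\phi_k^j=(\Gamma_k^j)^{-1}\phi^j$, extended by zero, and let $e_k^j=e^{-it_k^j\Delta}\phi_k^j$. The free flow preserves the form $(f,h)=\langle\nabla f,\nabla h\rangle$. By (3.5),

$$
(e_k^j,e_k^j)\to\|\nabla\phi^j\|_{L^2}^2,\qquad(u_k(0),e_k^j)\to\langle\nabla U_-^j,\nabla\phi^j\rangle .
$$

We claim that $(e_k^l,e_k^j)\to0$ for $l\ne j$. With $\tau_k=t_k^j-t_k^l$, this quantity equals $\langle e^{i\tau_k\Delta}\phi_k^l,-\Delta\phi_k^j\rangle$. After passing to a subsequence and possibly exchanging $l$ and $j$, one of three cases occurs.

- If $\lambda_k^l/\lambda_k^j\to0$, it is bounded by $\|\phi_k^l\|_{L^2}\|\Delta\phi_k^j\|_{L^2}\lesssim\lambda_k^l/\lambda_k^j$.

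- If the scales are comparable and $|\tau_k|/(\lambda_k^j)^2\to\infty$, then (2.3) applies, since $|\tau_k|\le T$. It gives the bound $|\tau_k|^{-1}\|\phi_k^l\|_{L^{2_*}}\|\Delta\phi_k^j\|_{L^{2_*}}\lesssim(\lambda_k^j)^2/|\tau_k|$.

- Otherwise the scales are comparable, $\tau_k/(\lambda_k^j)^2\to s_0\in\mathbb R$, and $d(x_k^l,x_k^j)/\lambda_k^j\to\infty$. Apply Lemma 3.1 to the free solutions $e^{it\Delta}e_k^l$ in the frame $\mathbf p_k^j$. The limit vanishes at time $-s_0$, hence also at time $0$.

This proves the claim. Expanding $\|\nabla(u_k(0)-\sum_je_k^j)\|_{L^2}^2\ge0$, we obtain

$$
\sum_j\big(2\operatorname{Re}\langle\nabla U_-^j,\nabla\phi^j\rangle-\|\nabla\phi^j\|_{L^2}^2\big)\le E^2 .
$$

Finally, let $\phi^j\to U_-^j$ in $\dot H^1$. ∎

### 3.2. The a priori estimate

**Proposition 3.4.** *Let $M$ be $T$-dispersive and $E>0$. There exist $\eta>0$ and $\Lambda<\infty$ with the following property. If $u$ solves (1.1) on a compact interval $I$ with $|I|\le T$, and*

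$$
\|u\|_{L^\infty(I;H^1)}\le E,\qquad\|u\|_{L^{2^*}(I\times M)}\le\eta,
$$

*then $\|u\|_{Z(I)}\le\Lambda$.*

*Proof.* Take $\Lambda=AE+1$, with $A$ as in (3.4), and suppose that no $\eta$ works. After shrinking and translating the intervals, we obtain solutions $u_k$ on $I_k=[0,T_k]$, bounded by $E$ in $H^1$, with

$$
\|u_k\|_{Z(I_k)}=\Lambda,\qquad\|u_k\|_{L^{2^*}(I_k\times M)}\le1/k .
$$

Extend $u_k$ to $\mathbb R$ by the free flow. Then (3.1) holds, and (3.3) follows from (2.6). Fix $0<\delta<1$ and define the set of concentration points

$$
\mathcal C_k=\Big\{(t,x,\lambda)\in I_k\times M\times(0,1/k]\ \Big|\ \lambda^{\frac{n-2}2}\,|u_k(t)_{x,\lambda}|\ge\delta\Big\}.
$$

*Step 1: finitely many frames capture $\mathcal C_k$.* Consider a frame with $\mathbf p_k\in\mathcal C_k$. Its limit $U(0)$ has mean of modulus at least $\delta$ on the unit ball. By the Sobolev inequality and (3.4),

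$$
\|\nabla U_-\|_{L^2}\gtrsim\delta/A. \tag{3.6}
$$

Suppose that pairwise orthogonal frames $\mathbf p_k^1,\dots,\mathbf p_k^\ell\in\mathcal C_k$ have been chosen, with $\ell\ge0$. Consider

$$
\limsup_{k\to\infty}\ \sup_{\mathbf p\in\mathcal C_k}\ \min_{j\le\ell}D(\mathbf p_k^j,\mathbf p),
$$

with the conventions $\min\emptyset=\infty$ and $\sup\emptyset=0$. If it is infinite, pass to a subsequence and add a frame in $\mathcal C_k$ that is orthogonal to the previous ones and has a limit as in Lemma 3.1. By (3.6) and Lemma 3.3, this process stops.

We thus obtain a subsequence, frames $\mathbf p_k^1,\dots,\mathbf p_k^\ell$ and $R<\infty$ such that, for large $k$,

$$
\min_{j\le\ell}D(\mathbf p_k^j,\mathbf p)\le R\qquad\forall\,\mathbf p\in\mathcal C_k. \tag{3.7}
$$

*Step 2: three regions.* For $(t,x)\in I_k\times M$, define $\lambda=\lambda(t,x)\in(0,\infty]$ by

$$
|u_k(t,x)|=2\delta\,\lambda^{-\frac{n-2}2}.
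$$

Split $I_k\times M$ into

$$
\Omega_1=\{\lambda>1/k\},\qquad\Omega_2=\{\lambda\le1/k,\ (t,x,\lambda)\notin\mathcal C_k\},\qquad\Omega_3=\{(t,x,\lambda)\in\mathcal C_k\}.
$$

On $\Omega_1$ we have $|u_k|^\alpha\lesssim k^2$. Since $p_0=2^*+\alpha$,

$$
\iint_{\Omega_1}|u_k|^{p_0}\lesssim k^{2-2^*}\longrightarrow0 .
$$

On $\Omega_2$ we have $|u_k(t)_{x,\lambda}|\le\frac12|u_k(t,x)|$. So (2.2) gives $|u_k|\lesssim\lambda\,\mathcal M|\nabla u_k|$ almost everywhere on $\Omega_2$. By the definition of $\lambda$, this reads

$$
|u_k|^{\frac n{n-2}}\lesssim\delta^{\frac2{n-2}}\,\mathcal M|\nabla u_k| .
$$

Since $p_0=\frac{nm}{n-2}$, the maximal inequality and (2.6) yield

$$
\iint_{\Omega_2}|u_k|^{p_0}\lesssim\delta^{\frac{2m}{n-2}}\,\|\nabla u_k\|_{L^m(I_k\times M)}^m\le C(E,\Lambda)\,\delta^{\frac{2m}{n-2}} .
$$

By (3.7), each point of $\Omega_3$ has, in one of the frames, coordinates $(s,y)$ with $|s|\le R$ and $|y|\le R$. At that point $|U_k^j(s,y)|\le R'$, where $R'=2e^{R(n-2)/2}$. Therefore

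$$
\iint_{\Omega_3}|u_k|^{p_0}\le\sum_{j\le\ell}\int_{J_k^j\cap[-R,R]}\int_{|y|\le R}\min\{|U_k^j|,R'\}^{p_0}\,d{\rm vol}_{g_k^j}\,ds .
$$

The integrands are bounded and converge in measure. By (3.4), Lemma 3.3 and $p_0\ge2$, the upper limit of the right side is at most

$$
\sum_{j\le\ell}\|U^j\|_{L^{p_0}(J^j\times\mathbb R^n)}^{p_0}\le A^{p_0}\sum_{j\le\ell}\|\nabla U_-^j\|_{L^2}^{p_0}\le(AE)^{p_0}.
$$

Adding the three contributions, we find

$$
\Lambda^{p_0}\le(AE)^{p_0}+C(E,\Lambda)\,\delta^{\frac{2m}{n-2}}.
$$

The constant does not depend on $\delta$. For small $\delta$, this contradicts $\Lambda=AE+1$. ∎

*Proof of Theorem 1.3.* The manifold is $1$-dispersive. The conservation laws give $\|u(t)\|_{H^1}\le E$ on $I_{\max}$, with $E$ depending only on $\|u_0\|_{H^1}$. Hence $\|u\|_{L^{2^*}(I\times M)}\lesssim E|I|^{1/2^*}$.

By Proposition 3.4, there is $\tau(E)>0$ such that $\|u\|_{Z(I)}\le\Lambda$ for every compact $I\subset I_{\max}$ with $|I|\le\tau(E)$. Proposition 2.1 then gives $I_{\max}=\mathbb R$, and (1.2) follows by summation. ∎

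### 3.3. Scattering on symmetric spaces

The preceding proof uses only that $M$ is $1$-dispersive, so (1.1) is globally well-posed on $\mathbb X$. It remains to bound the $L^{2^*}$ norm globally in time.

Let $b$ be the Busemann function of a geodesic ray in the direction of $\rho$, the half sum of the positive roots counted with multiplicity. It is smooth and convex, with $|\nabla b|=1$. Its gradient is invariant under a minimal parabolic subgroup, which acts transitively on $\mathbb X$. Thus $\nabla^2b$ is bounded and $\Delta b$ is constant, equal to $2|\rho|$. See [Ebe96].

**Lemma 3.5.** *Every global solution of (1.1) on $\mathbb X$ satisfies*

$$
\int_{\mathbb R}\int_{\mathbb X}|u|^{2^*}\le\frac n{2|\rho|}\,\sup_t\|u(t)\|_{L^2}\|\nabla u(t)\|_{L^2}.
$$

*Proof.* The operator $\mathcal A=\nabla b\cdot\nabla+|\rho|$ is skew-symmetric. Let $\Phi(f)=\operatorname{Im}\langle\mathcal Af,f\rangle$, so that $|\Phi(f)|\le\|f\|_{L^2}\|\nabla f\|_{L^2}$.

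For $u_\epsilon=e^{\epsilon\Delta}u$, the equation gives

$$
\tfrac d{dt}\Phi(u_\epsilon)=2\operatorname{Re}\langle\mathcal Au_\epsilon,-\Delta u_\epsilon\rangle+2\operatorname{Re}\langle\mathcal Au_\epsilon,e^{\epsilon\Delta}F(u)\rangle .
$$

Since $\Delta b=2|\rho|$, integration by parts turns the first term into $2\int\nabla^2b(\nabla u_\epsilon,\nabla\bar u_\epsilon)\ge0$. On a compact interval $I$, both $\mathcal Au$ and $F(u)$ lie in $L^2_{t,x}$. Integrating over $I$ and letting $\epsilon\to0$, we get

$$
\int_I2\operatorname{Re}\langle\mathcal Au,F(u)\rangle\,dt\le2\sup_t|\Phi(u(t))| .
$$

For almost every $t$, the function $|u(t)|^{2^*}$ belongs to $W^{1,1}$, and

$$
2\operatorname{Re}\langle\mathcal Au,F(u)\rangle=\int_{\mathbb X}\Big(\tfrac2{2^*}\nabla b\cdot\nabla|u|^{2^*}+2|\rho|\,|u|^{2^*}\Big)=\frac{4|\rho|}n\int_{\mathbb X}|u|^{2^*}.
$$

The lemma follows by letting $I$ exhaust $\mathbb R$. ∎

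*Proof of Theorem 1.1.* Let $E$ bound $\|u(t)\|_{H^1}$, and take $\eta$ and $\Lambda$ from Proposition 3.4 with $T=\infty$. By Lemma 3.5, $\mathbb R$ is a union of $C(E)$ intervals on which the $L^{2^*}_{t,x}$ norm of $u$ is at most $\eta$. Applying Proposition 3.4 to their compact subintervals gives $\|u\|_{Z(\mathbb R)}^{p_0}\le C(E)\Lambda^{p_0}$.

By (2.6) and (2.5), $u\in S(\mathbb R)$ and $F(u)\in N(\mathbb R)$. Then (2.4) shows that $e^{-it\Delta}u(t)$ is Cauchy in $H^1$ as $t\to\pm\infty$. ∎

*Proof of Corollary 1.5.* Given $u_+\in H^1$, the norm $\|e^{it\Delta}u_+\|_{Y([t_0,\infty))}$ is small for large $t_0$. The contraction of Proposition 2.1 therefore solves

$$
u(t)=e^{it\Delta}u_++i\int_t^\infty e^{i(t-t')\Delta}F(u(t'))\,dt'
$$

on $[t_0,\infty)$, and Theorem 1.1 extends $u$ to $\mathbb R$. Any solution scattering to $u_+$ satisfies the same equation and has small $Y$ norm near $+\infty$, so it coincides with $u$. The case of $u_-$ is symmetric. ∎

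### 3.4. Dispersion in negative curvature

Theorem 1.2 follows from Theorem 1.3 and the next statement.

**Proposition 3.6.** *Let $M$ be a simply connected manifold of dimension $n\ge2$ with bounded geometry and sectional curvature at most $-\kappa^2<0$. Then (1.3) holds.*

Fix $o\in M$. All constants below are independent of $o$. Put

$$
r=d(o,\cdot),\qquad\langle r\rangle=\sqrt{1+r^2},\qquad W=\nabla(r^2/2),\qquad B=\nabla W .
$$

Let $\theta\ge1$ be the volume density in normal coordinates at $o$, so that $W\log\theta=\operatorname{tr}B-n$. For $x\in M$, let $x_s=\exp_o(s\exp_o^{-1}x)$.

For a covariant tensor $\mathsf T$, write $B\cdot\mathsf T=\sum_i\mathsf T(\dots,B\,\cdot,\dots)$, with $B$ acting in the $i$-th slot, and $\mathsf T^{\rm rad}=\mathsf T(\nabla r,\dots,\nabla r)$. Note that $(\nabla^jh)^{\rm rad}=\partial_r^jh$ for a function $h$.

We have $B\nabla r=\nabla r$, and Hessian comparison gives $B\ge\kappa r\coth(\kappa r)$ on $(\nabla r)^\perp$. Diagonalizing $B$, we get

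$$
\langle B\cdot\mathsf T,\mathsf T\rangle\ge c\,\langle r\rangle\big(|\mathsf T|^2-|\mathsf T^{\rm rad}|^2\big). \tag{3.8}
$$

We use this through the following *damping principle*. Let $\mathsf T(s)$ be a tensor along the curve $x_s$, $0<s\le1$. Suppose that

$$
|s\nabla_s\mathsf T+B\cdot\mathsf T|\le a\,\langle r(x_s)\rangle,\qquad|\mathsf T^{\rm rad}|\le a,\qquad\limsup_{s\to0}|\mathsf T|\le a .
$$

Then $|\mathsf T|\lesssim a$. Indeed, (3.8) gives

$$
\tfrac s2\tfrac d{ds}|\mathsf T|^2\le\langle r(x_s)\rangle\big(ca^2+a|\mathsf T|-c|\mathsf T|^2\big),
$$

and the right side is negative once $|\mathsf T|$ exceeds a fixed multiple of $a$.

**Lemma 3.7.** *We have $|\nabla^jW|\lesssim\langle r\rangle$ for $j\ge0$, and $|\nabla^j\log\theta|\lesssim1$ for $j\ge1$.*

*Proof.* For $r\le1$, both bounds follow from bounded geometry, since the injectivity radius is infinite.

For $r\ge1$, we show by induction that $\nabla^jr$ is bounded for $j\ge1$. The case $j=1$ is trivial and $j=2$ is Hessian comparison. For $j\ge3$, differentiate $|\nabla r|^2=1$ exactly $j$ times and commute the derivatives. With $\mathsf T=\nabla^jr$, this gives

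$$
\nabla_{\nabla r}\mathsf T+(\nabla^2r)\cdot\mathsf T=O(1),
$$

because the remaining terms involve only derivatives of the curvature and $\nabla^ir$ with $1\le i<j$. Now $\mathsf T^{\rm rad}=\partial_r^jr=0$, and $\nabla^2r\ge\kappa$ on $(\nabla r)^\perp$. Hence $\frac12\partial_r|\mathsf T|^2\le-\kappa|\mathsf T|^2+C|\mathsf T|$, and $\mathsf T$ is bounded. As $W=r\nabla r$, the first assertion follows.

Consequently, commuting derivatives gives, for any smooth function $h$ and $j\ge1$,

$$
\nabla_W\nabla^jh+B\cdot\nabla^jh=\nabla^j(Wh)+O\Big(\langle r\rangle\sum_{1\le i<j}|\nabla^ih|\Big). \tag{3.9}
$$

Take $h=\log\theta$. Then $\nabla^j(Wh)=\nabla^j\operatorname{tr}B=O(\langle r\rangle)$. Moreover $\partial_r^jh$ is bounded, because $\partial_rh=\Delta r-\frac{n-1}r$. The second assertion follows by induction from (3.9) and the damping principle. ∎

For $0<t\le1$, set $\sigma=t/\langle r\rangle$. Let $\mathcal S^k$, for $k\ge0$, be the class of smooth functions or tensors $f(t,x)$ on $(0,1]\times M$ such that

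$$
|(t\partial_t)^i\nabla^jf|\lesssim\sigma^k\qquad\forall\,i,j\ge0 .
$$

For scalar $f$, define

$$
\mathcal Tf(t,x)=t\int_0^1f(st,x_s)\,ds .
$$

Then

$$
(t\partial_t+W)\,\mathcal Tf=tf,\qquad t\partial_t\mathcal Tf=\mathcal T(f+t\partial_tf). \tag{3.10}
$$

The point of the next lemma is that differentiating $\mathcal Tf$ gains a full power of $\sigma$.

**Lemma 3.8.** *If $f\in\mathcal S^k$, then $\mathcal Tf\in\mathcal S^k$ and $\nabla\mathcal Tf\in\mathcal S^{k+1}$.*

*Proof.* Let $h=\mathcal Tf$. By the second identity in (3.10), it suffices to estimate spatial derivatives. Since $\sigma(st,x_s)\le\sigma(t,x)$, differentiation under the integral gives

$$
|\partial_r^jh|+|\partial_r^j(t\partial_th)|\lesssim t\sigma^k\qquad\forall\,j\ge0.
$$

In particular $|h|\lesssim\sigma^k$. Next, differentiate $r\partial_rh=tf-t\partial_th$ radially $j-1$ times. This gives $r|\partial_r^jh|\lesssim t\sigma^k$, and therefore

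$$
|\partial_r^jh|\lesssim\sigma^{k+1}\qquad\forall\,j\ge1. \tag{3.11}
$$

We now prove $|\nabla^jh|\lesssim\sigma^{k+1}$ by induction on $j\ge1$. Fix $(t,x)$ with $x\ne o$, and let $\mathsf T(s)=(\nabla^jh)(st,x_s)$. By (3.9), (3.10) and the induction hypothesis,

$$
|s\nabla_s\mathsf T+B\cdot\mathsf T|\lesssim\langle r(x_s)\rangle\,\sigma(t,x)^{k+1}.
$$

By (3.11), $|\mathsf T^{\rm rad}|\lesssim\sigma(t,x)^{k+1}$. Finally, $\mathsf T(s)\to0$ as $s\to0$, since normal coordinates show that $|\nabla^jh|\lesssim t$ for $r\le1$. The damping principle completes the induction. ∎

*Proof of Proposition 3.6.* Let

$$
G_t=(4\pi it)^{-n/2}\,e^{ir^2/4t}\,\theta^{-1/2}.
$$

Using $W\log\theta=\operatorname{tr}B-n$, a direct computation gives

$$
(i\partial_t+\Delta)(G_ta)=G_t\Big(\tfrac it(t\partial_t+W)a+qa+\mathcal Da\Big),
$$

where $q=\theta^{1/2}\Delta\theta^{-1/2}$ and $\mathcal D=\Delta-\nabla\log\theta\cdot\nabla$. By Lemma 3.7, $q$ is a real element of $\mathcal S^0$, and $\mathcal Da\in\mathcal S^k$ whenever $\nabla a\in\mathcal S^k$.

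Define

$$
a_0=e^{i\mathcal Tq},\qquad a_{k+1}=a_0\,\mathcal T\big(i\,\overline{a_0}\,\mathcal Da_k\big).
$$

By Lemma 3.8 and induction, $a_k\in\mathcal S^k$ and $\nabla a_k\in\mathcal S^{k+1}$. By (3.10), the operator $\frac it(t\partial_t+W)+q$ annihilates $a_0$ and sends $a_{k+1}$ to $-\mathcal Da_k$. Hence, with $a=a_0+\dots+a_{3n}$ and $K_t=G_ta$,

$$
|K_t|\lesssim t^{-n/2},\qquad(i\partial_t+\Delta)K_t=R_t,\qquad R_t=G_t\,\mathcal Da_{3n}.
$$

Each derivative of $G_t$ costs at most $\sigma^{-1}$. Thus $|\nabla^jR_t|\lesssim t^{-n/2}\theta^{-1/2}\sigma^{n+1}$ for $j\le2n$. The volume element is $\theta\,r^{n-1}dr\,d\omega$, so $\|(1-\Delta)^nR_t\|_{L^2}\lesssim1$. By Sobolev embedding,

$$
\|e^{i\tau\Delta}R_t\|_{L^\infty}\lesssim1\qquad\forall\,\tau\in\mathbb R,\ 0<t\le1. \tag{3.12}
$$

It remains to justify Duhamel's formula for $K_t$. Fix $t\in(0,1]$ and $\psi\in C_c^\infty(M)$, and put $\psi_s=e^{i(s-t)\Delta}\psi$ for $0\le s\le t$. Then

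$$
\sup_s\|\langle r\rangle^l\nabla^j\psi_s\|_{L^2}<\infty\qquad\forall\,j,l\ge0. \tag{3.13}
$$

To see this, write $\Delta^j\psi_s=\mu(\sqrt{-\Delta})(1-\Delta)^L\Delta^j\psi$ with $\mu(\xi)=e^{i(t-s)\xi^2}(1+\xi^2)^{-L}$ and $L\ge2$. We have $|\hat\mu(\tau)|\lesssim\langle\tau\rangle^{-L}$. By finite propagation speed [CGT82], the $L^2$ norm of $\Delta^j\psi_s$ on $\{r\ge R\}$ is $O(R^{1-L})$. Local elliptic estimates now give (3.13).

For $s$ bounded away from $0$, the functions $K_s$, $\nabla K_s$, $\Delta K_s$ and $\partial_sK_s$ are $O(\langle r\rangle^2\theta^{-1/2})$. So (3.13) allows us to differentiate and integrate by parts, and

$$
\tfrac d{ds}\langle K_s,\psi_s\rangle=-i\langle R_s,\psi_s\rangle .
$$

To find the limit as $s\to0$, split the integral $\langle K_s,\psi_s\rangle$ with a smooth cut-off near $o$.

- In normal coordinates, the inner part is $(e^{is\Delta_{\mathbb R^n}}h_s)(0)$, where $h_s$ is bounded in $C_c^\infty(\mathbb R^n)$ and $h_s(0)=a(s,o)\overline{\psi_s(o)}$. Since $a(s,o)\to1$, it tends to $\overline{\psi_0(o)}$.

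- In the outer part, integrate by parts repeatedly using $e^{ir^2/4s}=\frac{2s}{ir}\partial_re^{ir^2/4s}$. By Lemma 3.7 and (3.13), this part is $O(s^l)$ for every $l$.

Consequently,

$$
\overline{e^{-it\Delta}\psi(o)}=\langle K_t,\psi\rangle+i\int_0^t\langle e^{i(t-s)\Delta}R_s,\psi\rangle\,ds .
$$

By (3.12), the right side is $O(t^{-n/2}\|\psi\|_{L^1})$, uniformly in $o$. Complex conjugation gives the other sign of time. ∎

### 3.5. Necessity of the growth in (1.2)

**Proposition 3.9.** *For every $n\ge3$, some manifold satisfying the hypotheses of Theorem 1.2 carries a nonzero solution $u=e^{-i\omega t}Q$ of (1.1), with $Q\in H^1$. This solution does not scatter, and $\|u\|_{Z(I)}^{p_0}$ is a positive multiple of $|I|$.*

*Proof.* Equip $\mathbb R^n$ with the metric $dr^2+f(r)^2g_{\mathbb S^{n-1}}$, where $f''=\chi f$, $f(0)=0$ and $f'(0)=1$. Here $\chi$ is smooth, $1\le\chi\le4$, $\chi=1$ on $[0,R]$, and $\chi=4$ on $[R+1,\infty)$.

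Since $(f'^2)'=\chi\,(f^2)'$, the radial and tangential curvatures $-\chi$ and $(1-f'^2)/f^2$ lie in $[-4,-1]$. For large $r$, we have $f=c_1e^{2r}+c_2e^{-2r}$ with $c_1>0$. So the geometry is bounded and $\Delta r\to2(n-1)$.

Let $\omega=\frac12(n-1)^2$ and

$$
\mathcal J(v)=\|\nabla v\|_{L^2}^2-\omega\|v\|_{L^2}^2+\tfrac2{2^*}\|v\|_{L^{2^*}}^{2^*}.
$$

Apply the inequality $\int|\nabla v|^2\ge\int(\operatorname{div}X-|X|^2)|v|^2$ to a smooth vector field $X$ equal to $(n-1)\nabla r$ for $r\ge1$. For a sufficiently large ball $\Omega$, it gives

$$
\|\nabla v\|_{L^2}^2\ge\tfrac34(n-1)^2\|v\|_{L^2}^2-C\|v\|_{L^2(\Omega)}^2 .
$$

Hence the quadratic part of $\mathcal J$ is the square of an equivalent $H^1$ norm, minus $C\|v\|_{L^2(\Omega)}^2$. Since $\|v\|_{L^2(\Omega)}\lesssim\|v\|_{L^{2^*}}$, the functional $\mathcal J$ is coercive. By Rellich's theorem, it is weakly lower semicontinuous.

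The first Dirichlet eigenvalue of the hyperbolic ball $\{r<R\}$ tends to $\frac14(n-1)^2<\omega$ as $R\to\infty$. So $\inf\mathcal J<0$ for large $R$. A minimizer $Q$ is then nonzero and satisfies $\Delta Q+\omega Q=F(Q)$, which means that $e^{-i\omega t}Q$ solves (1.1).

Suppose that this solution scattered. Then $e^{-it(\Delta+\omega)}Q$ would converge in $L^2$ to a fixed vector of this unitary group. The distance to a fixed vector is constant in time, so $Q$ itself would be fixed. This gives $F(Q)=(\Delta+\omega)Q=0$, a contradiction. ∎
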